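# An O(log log n)-approximation to high-dimensional Earth Mover's Distance in near-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate the Earth Mover's Distance between two sets of n points in ℓ_p^d, for any fixed 1 ≤ p ≤ 2, within a factor O(log log n) in time nd·polylog n. The best previous factors in this running time were about log n for ℓ₁ and about √(log n) for ℓ₂.

## 1. Introduction

For multisets A, B ⊂ ℝ^d of n points each, EMD(A,B) is the minimum total length of a perfect matching between A and B. Write Õ to hide powers of log n. How well can EMD be approximated in time Õ(nd)?

**Previous results.** In constant dimension, near-linear time suffices for a constant factor [Ind07], and even for 1+ε [SA12]. These methods scale exponentially with d. In high dimension there have been two near-linear-time methods.

- *Random trees* [Cha02, IT03, AIK08] give a factor O(log n·poly(log log n)) [CJLW22]. Any method that embeds EMD into ℓ₁ must lose Ω(log n) [KN06, AIK08].
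- *Spanners built by locality-sensitive hashing* [HIS13], combined with fast transshipment [Li20, ASZ20], give a factor O(c). The time is Õ(dn^{1+1/c}) for ℓ₁ and Õ(dn^{1+1/c²}) for ℓ₂.

The (1+ε)-approximations of [AZ23, BCJW25] take time n^{2−poly(ε)}. See [APSZ26] for a recent account. To my knowledge, no factor (log n)^{o(1)} was known in time Õ(nd).

| Factor in time Õ(nd) | Best previous | This paper |
|---|---|---|
| ℓ₁ | O(log n / log log n) | O(log log n) |
| ℓ₂ | O(√(log n / log log n)) | O(log log n) |

**Theorem 1.** Fix p ∈ [1,2]. There is a randomized algorithm that, given n-point multisets A, B ⊂ ℓ_p^d, runs in time Õ(nd) and with probability at least 1−1/n outputs a number between EMD(A,B) and O(log log n)·EMD(A,B).

There is no assumption on the dimension or the aspect ratio. The model is a real RAM with floor, exp, log and sampling from standard distributions.

The algorithm estimates the cost and does not output a matching of that cost. I do not obtain a constant factor. Spanners reach the factor of Theorem 1 only with a superpolylogarithmic overhead, namely n^{Θ(1/log log n)} for ℓ₁ and n^{Θ(1/(log log n)²)} for ℓ₂.

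**Method.** Bakshi, Indyk, Jayaram, Silwal and Waingarten [BIJSW23] estimate the Chamfer distance in three steps. They compute crude upper bounds on all terms of a sum, sample terms in proportion to these bounds, and evaluate only the sampled terms accurately. The crudeness then affects the number of samples and not the approximation factor. Indyk [Ind07] used a related idea for planar EMD.

We apply this principle with the bounds supplied by a crude matching. The difficulty is that EMD is not a sum of terms that can be evaluated separately. Three ingredients overcome this.

1. A local algorithm approximates EMD truncated at radius R in the cube {0,1}^K within a constant factor, in time K^{O(R)} per query (§3).
2. EMD in a cube of polylogarithmic dimension decomposes into weighted truncated problems, with total loss O(log log n) (§4).
3. General instances reduce to such cubes, to small cells, and to one problem of small dimension (§5).

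## 2. Preliminaries

Assume n is large. Let λ = Θ(log n) be a power of two, and put

L = log log n, K = λ³, ε = λ⁻⁵.

"W.h.p." means with probability 1−n^{−C}, where C can be made as large as needed by enlarging λ. After Lemma 3, all our estimates are bounded by a fixed power of n and the optimum is at least 1. We therefore ignore failures of such events when taking expectations. Hamming distance is denoted H.

**Transport norms.** For a pseudometric D on a finite set and a real vector a on that set, define

‖a‖_{D,r} = max{⟨a,f⟩ : f is 1-Lipschitz for D and |f| ≤ r}.

If a sums to zero, ‖a‖_D is the same maximum without the bound on |f|.

By LP duality, ‖a‖_{D,r} is the least cost of writing a as a nonnegative combination of *dipoles* δ_x−δ_y, priced D(x,y), and *monopoles* ±δ_x, priced r. An optimum can be taken to be a fractional partial matching between the positive and negative parts of a, with edges of length at most 2r. It can be taken integral when a is integral. For ‖a‖_D only dipoles are allowed. In particular, for α, α′ ≥ 0,

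‖αδ_x − α′δ_y‖_{D,r} ≤ min(α,α′)·D(x,y) + r|α−α′|.  (1)

**Grids and sketches.** From now on D is the ℓ₁ distance. A randomly shifted grid of side w separates x and y with probability at most D(x,y)/w. It keeps them together with probability at most e^{−D(x,y)/w} [BIJSW23, Appendix A]. So w.h.p. input points sharing a cell are within distance λw.

A *sketch* σ with k bits and width w uses k independent such grids and gives each cell an independent random bit, in the style of [KOR00]. Then H(σx,σy) is binomial, and

(k/4)·min(D(x,y)/w, 1) ≤ E H(σx,σy) ≤ k·D(x,y)/(2w).  (2)

**Lemma 2 (importance sampling).** Let z_i be vectors in a k-dimensional normed space with ‖z_i‖ ≤ β_i, and let β = Σβ_i. Draw t independent indices with probabilities β_i/β and average the vectors βz_i/β_i. The expected distance of the average from Σz_i is at most β√(k/t).

*Proof.* John's theorem gives a Euclidean norm with |z| ≤ ‖z‖ ≤ √k·|z|. Each sample is unbiased and has Euclidean norm at most β. So the mean squared Euclidean error is at most β²/t. ∎

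**Results used without proof.**

- **Transshipment.** In an undirected graph with polynomial aspect ratio, the shortest-path transport norm can be approximated within a factor 2 in time near-linear in the number of edges, w.h.p. [Li20]. On k vertices it can be computed exactly in Õ(k³) operations [Orl93].
- **Random greedy independent set** [YYI09]. Order the vertices of a graph (V,E) uniformly at random. To test a vertex, recursively test its earlier neighbours in order. Reject it as soon as one of them is accepted, and accept it otherwise. The accepted vertices form a maximal independent set. The expected number of calls, summed over all starting vertices, is at most |V|+|E|.

**Lemma 3 (preprocessing).** It suffices to prove Theorem 1 with success probability 3/4 under these assumptions:

- p = 1, and the points have integer coordinates and diameter at most n¹⁰;
- we are given a perfect matching M₀ of cost U, where 1 ≤ OPT ≤ U ≤ λ³·OPT and OPT = EMD(A,B).

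*Proof.* The following steps take time Õ(nd) and all succeed with probability at least 0.98. Taking the median of O(log n) independent runs then amplifies the overall success probability.

*Reducing p.* If p > 1, apply a λ×d matrix of independent p-stable entries, scaled by 1/λ. Each new ℓ₁ distance has expectation O_p(1) times the old distance. W.h.p. it is also Ω(1) times the old distance, since at least a quarter of its λ summands exceed their median. So EMD changes by a constant factor with probability 0.99.

*Bounding the diameter.* Project onto a vector of independent Cauchy entries. With probability 1−O(1/n), all distances change by a factor at most n³ in either direction. Hence the sorted matching has true cost U₀ ∈ [OPT, n⁶·OPT]. Output 0 if U₀ = 0.

With probability 1−O(1/n), a grid of side nU₀ separates no optimal pair and has cells of diameter at most λnU₀. Translate each nonempty cell so that one of its points is at the origin. Give the points of the i-th cell an extra coordinate iU₀. This preserves EMD, because any pair across cells costs at least U₀.

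*Rounding.* Round to a randomly shifted grid of side w = U₀/n⁸ and divide by w. By Chernoff bounds, w.h.p. each distance D becomes an integer in [D/(2w)−λ, 2D/w+λ]. Since nλw = o(OPT), EMD is preserved up to scaling and a constant factor. The diameter is now at most n¹⁰.

*The crude matching.* Take independent grids whose sides 2^j range from 1/(2λ) to at least n¹⁰. Level j is the common refinement of the grids of side at least 2^j, and there is a single cell above the top level. Match greedily inside cells, from the bottom up.

Pairs matched at the bottom cost zero w.h.p. The number of points of A still unmatched after level j is at most the number of optimal pairs separated at that level. This number has mean at most 2·OPT/2^j. A pair matched at the next level costs at most λ2^{j+1}. So E U = O(λ²)·OPT, and Markov's inequality finishes the proof. ∎

## 3. A local algorithm for truncated EMD

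Let R ≤ K be a power of two. Let a be an integer vector on a Hamming cube of dimension at most K, accessible by queries. Place |a(v)| *tokens* at each vertex v, with the sign of a(v). Call a weight function ω on the support of a *slow* if

1 ≤ ω ≤ K and |ω(u)−ω(v)| ≤ H(u,v)/(1000R).

**Lemma 4.** A randomized algorithm that does not know ω assigns a cost c(x) ∈ [0,R] to every token x. Each c(x) can be computed with K^{O(R)} time and queries. For every fixed slow ω,

‖ωa‖_{H,R} ≤ 2Σ_x ω(x)c(x) always, and E Σ_x ω(x)c(x) = O(‖ωa‖_{H,R}).

We simulate rounds of local improvement, as in [NO08, YYI09]. The exponent is linear in R because a constant number of rounds suffices each time the radius doubles.

*Proof.* Put V = ‖ωa‖_{H,R} and Ω = Σ_x ω(x). The test function sign(a)/2 shows that Ω ≤ 2V. All random choices below are drawn when first needed and then stored.

**Step 1: a sparse metric on tokens.** For each pair u,v with a(u) > 0 > a(v) and H(u,v) ≤ 2R, do the following R² times independently. Apply independent random cyclic shifts to the token lists at u and at v. For each i ≤ min(|a(u)|,|a(v)|), join the two i-th tokens by an edge of length H(u,v).

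Let G ≥ H be the resulting shortest-path metric on tokens. A token has at most R²K^ℓ ≤ K^{3ℓ} edges of length ℓ. So its G-ball of radius ℓ can be listed in time K^{O(ℓ)}.

An *r-matching* M is a partial matching of positive to negative tokens whose pairs have G-distance at most 2r. Let c_M(x) be half the distance from x to its partner, or r if x is unmatched. The *weighted cost* of M is Σω(x)c_M(x).

Let W* be the least weighted cost of an R-matching. Clearly W* ≥ Ω/2. We claim that

E W* ≤ 8V.  (3)

Take an optimal fractional partial matching for ωa, with flows f_{uv}. Match f_{uv}/max(ω(u),ω(v)) units of tokens between u and v, measuring lengths by H for now. These units have weighted cost at most f_{uv}H(u,v). They leave additional unmatched weight at most f_{uv}H(u,v)/(1000R), priced at R per unit. The total weighted cost is therefore at most 2V. By integrality of bipartite matching, some integers z_{uv} achieve the same bound.

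In each repetition for (u,v), put mass R⁻² on the first z_{uv} edges. The load of a token has mean at most 1 and variance at most R⁻². Its expected excess over 1 is thus at most 1/R. Removing excess mass at x costs at most 3Rω(x) per unit. We obtain a fractional matching on the edges of G of expected weighted cost at most 2V+3Ω ≤ 8V. Integrality gives (3).

**Step 2: one round of improvement.** Fix r ≤ R and an r-matching M of weighted cost W. For a token set S, let opt(S) be the least *unweighted* cost of an r-matching on S. This is the norm ‖·‖_{G,r} of the signed indicator of S.

Call S *short* if its tokens can be ordered so that consecutive G-distances sum to at most 100r. Subsets of short sets are short. On a short set, ω varies by a factor at most 1.1.

A *move* is a nonempty short set S that is closed under taking M-partners and satisfies opt(S) ≤ c_M(S)/2. Applying a move means rematching S optimally. This saves at least 45% of the weighted cost of S.

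Take any maximal family of disjoint moves. Let Z be its union and W_Z the weighted cost of Z. We claim that

W ≤ 3W* + 4W_Z.  (4)

Delete the pairs longer than 2r from an optimal R-matching. This gives an r-matching M* of weighted cost at most W*. Write c = c_M and c* = c_{M*}, and give each token the *mass* c+c* ≤ 2r.

Each component of M ∪ M* is a path or a cycle. It consists of M-pairs and M-unmatched tokens, each of mass at most 4r, linked by M*-edges. A component of mass at most 100r is one *segment*. Cut every other component greedily at M*-edges into segments of mass between 40r and 100r.

Every segment S is short, because its length is at most its mass. It is also closed under M. At most two of its tokens lose their M*-partners, and this happens only if its mass is at least 40r. Hence

opt(S) ≤ c*(S) + (c(S)+c*(S))/20.

By maximality, S∖Z is not a move. The triangle inequality for the norm then gives

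c(S∖Z) ≤ 2·opt(S∖Z) ≤ 2·opt(S) + 2c(S∩Z).

Together these imply 0.9·c(S) ≤ 2.1·c*(S) + 3c(S∩Z). Inserting weights loses a factor 1.1, and summing over segments proves (4).

Applying all moves of the family therefore leaves weighted cost at most W − 0.45W_Z ≤ 0.9W + W*.

**Step 3: local simulation.** A token lies in K^{O(r)} short sets. The moves containing it can be listed with K^{O(r)} time and queries to M and a. The intersection graph of all moves has at most K^{O(r)}Ω vertices and edges.

Run the random greedy test on this graph, and abort any top-level test that exceeds K^{Cr} calls. Apply exactly the moves whose tests finish and accept. These are a subfamily of the greedy maximal family.

By [YYI09] and Markov's inequality, the expected number of aborted tests is at most K^{O(r)−Cr}Ω. A move has weighted cost at most 101r²K. For a large constant C, aborting therefore loses at most Ω/2 ≤ W* in expectation. The new matching has expected weighted cost at most 0.9W + 2W*. A partner in it can be found with K^{O(r)} time and queries to M and a, in the worst case.

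Start with the empty matching at r = 1, whose cost is Ω ≤ 2W*. Perform ten rounds for each r = 1, 2, 4, …, R. Ten rounds turn expected cost at most 140W* into expected cost at most

0.35·140W* + 20W* ≤ 70W*.

Doubling r at most doubles the cost. So the final R-matching M has expected weighted cost at most 70W*. The time per query is the product of the K^{O(r)} factors over all rounds, which is K^{O(R)}.

Output c = c_M. The bound on the expectation follows from (3). The other inequality follows by applying (1) to each matched pair. ∎

Fix a power of two R = Θ(log n / L), small enough that a query in Lemma 4 takes time at most n^{0.1}. Note that e^{−R} is smaller than every fixed inverse power of λ.

## 4. Cubes of polylogarithmic dimension

Let P ⊂ {0,1}^K have at most 2n points, let a be a real vector on P, and let V = ‖a‖_{H,K}. Put J = log₂(K/R) = O(L).

Let I₀ = [K], and form I_{j+1} by keeping each element of I_j independently with probability 1/2. Let H_j be Hamming distance on the coordinates I_j. For x ∈ P define

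Λ_x(t) = ln Σ_{y∈P} exp(−t·H(x,y)),

F_{x,j}(α,θ) = ln Σ_{y∈P} exp(θ·H(x,y) − α·H_j(x,y)).

For t ≥ 0, the function Λ_x is nonincreasing with values in [0, ln 2n]. Define

κ_j(x) = F_{x,j}(1/64,0) − F_{x,j}(1,0),

ω_j = 1 + κ_j/(2000R),

V_j = 2^j·‖ω_j a‖_{H_j,R}.

The function κ_j takes values in [0, ln 2n] and is 2-Lipschitz for H_j. So ω_j is a slow weight on the projection of P to I_j. One value of ω_j can be computed exactly in time O(nK).

**Lemma 5.** There is a constant C and a random ξ ≥ 0 with Eξ ≤ ε‖a‖₁ such that

V ≤ C·Σ_{j=0}^J V_j + ξ and E Σ_{j=0}^J V_j = O(L)·V.

The weight κ_j(x) measures how fast P grows around x at level j. These growth rates telescope, as in the analyses of [FRT03, CJLW22].

*Proof.* **Concentration.** Fix x, j, θ and 0 < α ≤ 1, and put q = 2^{−j}. With probability at least 1−3e^{−R},

Λ_x(2αq−θ) − 2R ≤ F_{x,j}(α,θ) ≤ Λ_x(0.6αq−θ) + R.  (5)

Indeed, H_j(x,y) is binomial with parameters H(x,y) and q. So E e^{−αH_j} ≤ e^{−0.6αqH}, and Markov's inequality gives the upper bound.

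Also E e^{H_j} ≤ e^{2qH}, so each y violates H_j ≤ 2qH+R with probability at most e^{−R}. With probability at least 1−2e^{−R}, the other points y carry at least half of the sum defining Λ_x(2αq−θ). This gives the lower bound.

Call x *good* if (5) holds for all j ≤ J+2 and all (α,θ) ∈ {(1/64,0), (1,0), (1,±2^{−j}/4)}. A point is bad with probability O(Le^{−R}). For good x, (5) gives

Λ_x(2^{−j}/32) − Λ_x(0.6·2^{−j}) − 3R ≤ κ_j(x) ≤ Λ_x(2^{−j−7}) − Λ_x(2^{−j+1}) + 3R.  (6)

**Upper bound on ΣV_j.** For good x, the weight ω_j(x) is at most the deterministic number

w_j(x) = 2 + (Λ_x(2^{−j−7}) − Λ_x(2^{−j+1}))/R.

These numbers telescope:

Σ_j w_j(x) ≤ 2(J+1) + 8·ln(2n)/R = O(L).

Decompose a optimally into dipoles and monopoles. By (1), a unit dipole δ_x−δ_y contributes at most 2·2^j·ω_j(x)H_j(x,y) to V_j. The expectation of this is at most 2w_j(x)H(x,y) + K^{O(1)}e^{−R}. Since H(x,y) ≥ 1, the sum over j is O(L)·H(x,y).

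A unit monopole at x contributes at most 2^jR·ω_j(x) ≤ Kω_j(x) to V_j. Summed over j, this has expectation O(L)·K. Hence E ΣV_j = O(L)·V.

**Upper bound on V.** Let f attain V, so f is 1-Lipschitz and |f| ≤ K. Put f₀ = f and f_{J+1} = 0. For 1 ≤ j ≤ J, put θ = 2^{−j−4} and

f_j(x) = θ⁻¹·ln [ Σ_y exp(θf(y) − H_{j+2}(x,y)) / Σ_y exp(−H_{j+2}(x,y)) ].

Then |f_j| ≤ K, and f_j is (2/θ)-Lipschitz for H_{j+2}. Since |f(y)−f(x)| ≤ H(x,y), every good x satisfies

θ·|f_j(x)−f(x)| ≤ F_{x,j+2}(1,θ) − F_{x,j+2}(1,−θ) ≤ Λ_x(2^{−j}/16) − Λ_x(0.6·2^{−j}) + 3R.  (7)

Let g_j = f_j − f_{j+1} for 0 ≤ j ≤ J, so that f = Σg_j. The sets I_j are nested, so g_j is O(2^j)-Lipschitz for H_j. Apply (7) at j and j+1, and then the left inequality of (6). For good x and a constant C′ this gives

|g_j(x)| ≤ 48·2^j(κ_j(x)+6R) ≤ C′·2^jR·ω_j(x).

For the two end cases we used f₀ = f and |f_{J+1}−f| ≤ K = 2^JR.

Let ḡ_j be g_j clipped to the interval ±C′2^jRω_j. It is still O(2^j)-Lipschitz. It differs from g_j only at bad points, and there by at most 2K. Since ω_j is slow, ḡ_j/ω_j is O(2^j)-Lipschitz for H_j and is bounded by C′2^jR. Therefore

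⟨a, ḡ_j⟩ = ⟨ω_j a, ḡ_j/ω_j⟩ = O(V_j).

Sum over j and take ξ = 2K(J+1)·Σ_{x bad}|a(x)|. ∎

Call a random V̂ ≥ 0 a **δ-estimate** of a number V if

E V̂ ≤ O(L)·V + δ and E max(V−V̂, 0) ≤ δ.

In our application the entries of a are expensive to compute, but crude bounds on them are known.

**Proposition 6.** Let a = Σ_i a_iδ_{v_i} have at most 2n terms. The vertices v_i ∈ {0,1}^K and bounds β_i ≥ |a_i| are given, and the a_i are available by queries. Put β = Σβ_i. An O(εβ)-estimate of ‖a‖_{H,K} can be computed in time Õ(n) with Õ(n^{0.1}) queries.

*Proof.* Take P = {v_i}, η = ε/K³ and t = η⁻². Treat each level j as follows.

Project the terms to I_j. Let β(v) be the sum of the bounds of the terms at the projected vertex v. When v is first queried, estimate its entry by Lemma 2 with t samples. Round the result towards zero to a multiple of u = ηβ/n, and call it â(v).

Then |â(v)| ≤ β(v), and the expected ℓ₁ error of â is at most 3ηβ. An ℓ₁ change of 1 alters V_j by at most 2^jR·K ≤ K². So replacing a by â changes V_j by O(K²ηβ) in expectation.

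Apply Lemma 4 to the integer vector â/u. Sample v with probability β(v)/β, and then a uniform token x at v. Compute

β·(|â(v)|/β(v))·ω_j(v)·c(x),

or 0 if v has no token. This number lies in [0, βKR] and has mean u·Σ_x ω_j(x)c(x). Average t samples and multiply by 2^{j+1}. The expected sampling error is O(K²ηβ).

Output C times the sum over all levels. The errors total O(LK²ηβ) = O(εβ), so Lemmas 4 and 5 give the guarantee. We make only polylogarithmically many evaluations of ω_j and of c, which gives the time and query bounds. ∎

## 5. General point sets

Assume the setting of Lemma 3. Let X consist of the 2n input points, and let b = Σ_{x∈A}δ_x − Σ_{y∈B}δ_y. Then OPT = ‖b‖_D.

Let μ = ⌊c₀·log n / L⌋ for a small constant c₀ > 0, and let m = 2^μ. Let N consist of m independent uniform samples from X, and put ρ(x) = D(x,N). As in [TZ05], w.h.p.

for every x ∈ X, at most 2λn/m points y satisfy D(x,y) < ρ(x).  (8)

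Indeed, N misses the 2λn/m points nearest to x with probability at most e^{−λ}. Fix such an N. One value ρ(x) costs O(md) time, so we can afford it only for sampled points.

A *scale* is a power of two s with 1 ≤ s ≤ 2n¹⁰. Let φ_s(x) be the piecewise linear function of ρ(x) that equals 1 at s and vanishes outside (s/2, 2s). It is (2/s)-Lipschitz. At most two scales have φ_s(x) > 0, and Σ_s φ_s(x) = 1 whenever ρ(x) > 0. Define

T_s = ‖φ_s b‖_{D,s},

T_N = max{⟨b,f⟩ : f is 1-Lipschitz and vanishes on N}.

Then

T_N ≤ 2·Σ_s T_s and Σ_s T_s ≤ 12·OPT.  (9)

For the first inequality, write ⟨b,f⟩ = Σ_s⟨φ_s b, f⟩. On the support of φ_s we have |f| ≤ ρ ≤ 2s, so f can be clipped to [−2s,2s] in that term. For the second, (1) shows that an optimal pair (x,y) contributes at most 3D(x,y) at each of at most four scales.

### 5.1 One scale

**Proposition 7.** An O(εU)-estimate of T_s can be computed in time Õ(nd).

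*Proof.* Let σ be a sketch with K bits and width s. Put

D_σ(x,y) = (s/K)·H(σx,σy), D′ = D + D_σ, r = s/λ².

By (2), E D_σ ≤ D/2. By (2) and a Chernoff bound, w.h.p. min(D,s) ≤ 8D_σ + r for all pairs.

Partition X into cells Q using a random grid of side r. With a = φ_s b, define

T′ = ‖a‖_{D_σ,s} + Σ_Q ‖a·1_Q‖_{D′,r}.

*First, T_s ≤ 16T′ w.h.p.* Let f attain T_s. Then |f(x)−f(y)| ≤ 2·min(D,s) ≤ 16D_σ + 2r. The function

g(x) = min_y (f(y) + 16·D_σ(x,y))

is 16-Lipschitz for D_σ and satisfies |g| ≤ s. The remainder f−g lies in [0,2r] and is 16-Lipschitz for D′. Writing f = g + (f−g) proves the claim.

*Second, E T′ ≤ 4T_s.* A unit dipole contributes at most D_σ + D′ + 2r·1[separated by the grid] to T′. This has mean at most 4D. A unit monopole contributes at most s+r.

It remains to estimate the two parts of T′. We output 16 times the sum of the two estimates.

**The cube part.** This is s/K times the norm ‖·‖_{H,K} of the image of a under σ. Write

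a = Σ_{(x,y)∈M₀} (φ_s(x)δ_x − φ_s(y)δ_y).

A pair with σx ≠ σy gives two terms, each with bound 1. A pair with σx = σy gives one term, with bound 2D(x,y)/s. The sum β of the bounds has mean O(KU/s), and a term can be evaluated in time O(md). Proposition 6 gives an estimate with expected additive error O(εU), in time Õ(nd).

**The cells.** Let β_Q be the sum of 3D+D_σ over the pairs of M₀ inside Q, plus r for each pair with exactly one endpoint in Q. By (1), ‖a·1_Q‖_{D′,r} ≤ β_Q. Also E Σβ_Q = O(U).

We show below that the value of any one cell can be overestimated by a factor at most O(L), in time Õ(nd). Cap this approximation at β_Q, and apply Lemma 2 with k = 1 and t = ε⁻². This gives the required estimate of the sum over cells.

W.h.p. every cell has diameter at most λr < s/2. If a cell contains a point with φ_s > 0, then by (8) it has at most 2λn/m points. Larger cells therefore have value zero. For a smaller cell, evaluate φ_s at all its points in time Õ(nd).

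Next build a spanner on the cell for the ℓ₁ metric D′, following [HIS13]. For each of the O(log n) relevant powers of two ℓ, intersect ⌊μ/2⌋ random grids of side 2ℓ and put a star on each part. Repeat this ⌈λ2^{μ/2}⌉ times.

W.h.p. every pair at distance at most ℓ shares some part, and all parts have diameter O(ℓλ/μ). So the stretch is O(λ/μ) = O(L). The spanner has Õ(2^{μ/2}n/m) = Õ(n) edges and takes time Õ(nd) to build.

Merge coincident points. Add a vertex that absorbs the imbalance and is joined to every point by an edge of length r. Now apply [Li20]. ∎

### 5.2 Transport between the sampled points

The quantity T_N allows free transport between points of N. The next proposition accounts for the missing cost.

**Proposition 8.** In time Õ(nd) we can compute T̂ ≥ 0 such that E T̂ = O(OPT) and, with probability at least 0.95,

OPT ≤ O(T̂ + T_N) + o(OPT).

*Proof.* We map X into a graph Y so that almost all of the relevant mass lies on few vertices. Then we apply Lemma 2 to vectors.

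**The graph.** Put k = 200μλ. For each scale s, take a sketch τ_s with k bits and width λs, and put

D_s(x,y) = (s/(200μ))·H(τ_s x, τ_s y).

Then E D_s ≤ D/2, and always D_s ≤ λs. The graph Y consists of:

- the complete graph on N, with lengths D;
- for each scale s and each c ∈ N, a copy of the cube {0,1}^k with edge length s/(200μ), whose vertices are written (s,c,v);
- for all s and all c,c′ ∈ N with D(c,c′) ≤ λs/2, an edge of length s from c′ to (s,c,τ_s c′).

With probability 1−o(1),

all distances in Y between points of N are at least D/8.  (10)

To see this, consider an excursion from c′ to c″ through one cube of scale s. Its length is at least 2s + D_s(c′,c″), and D(c′,c″) ≤ λs. If D(c′,c″) ≤ s, the term 2s suffices. Otherwise (2) and a Chernoff bound give D_s ≥ D/8, except with probability e^{−6μ}. A union bound over the O(λ·4^μ) triples (s,c′,c″) proves (10).

**The map.** If φ_s(x) > 0, let π_s(x) be the probability vector on N proportional to

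h_c(x) = max(0, e^{−D(x,c)/s} − 1/(20m)).

Here Σ_c h_c(x) ≥ e⁻² − 1/20 > 1/20. If also φ_s(y) > 0 and D(x,y) ≤ s, then

Σ_c |h_c(x)−h_c(y)| ≤ (2D(x,y)/s)·Σ_c e^{−D(x,c)/s} ≤ (4D(x,y)/s)·Σ_c h_c(x).

Hence

‖π_s(x)−π_s(y)‖₁ ≤ 8D(x,y)/s.  (11)

Define a probability measure ν_x on Y. If ρ(x) = 0, put ν_x = δ_x. Otherwise put

ν_x = Σ_{s,c} φ_s(x)·π_s(x)_c·δ_{(s,c,τ_s x)}.

Extend ν linearly to vectors on X. One measure ν_x can be computed in time Õ(md).

Let x* be a point of N nearest to x. If π_s(x)_c > 0, then D(x*,c) ≤ s(2 + ln 20m) ≤ λs/2, so x* is attached to the cube (s,c). Thus the support of ν_x lies within distance

ℓ(x) = Σ_{s: φ_s(x)>0} (s + D_s(x,x*))

of x*. We have E ℓ(x) = O(ρ(x)), and always ℓ(x) = O(λρ(x)).

We claim that, for a constant C,

E‖ν_x−ν_y‖_Y = O(D(x,y)), and always ‖ν_x−ν_y‖_Y ≤ β_{xy} := Cλ·D(x,y) + Σ_s D_s(x,y).  (12)

Suppose first that D(x,y) > ρ(x)/2. Route all mass through x* and y*, at cost at most ℓ(x) + ℓ(y) + D(x*,y*). Both ρ(x) and ρ(y) are O(D(x,y)), so (12) follows.

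Now suppose that 0 < D(x,y) ≤ ρ(x)/2. All scales involved are Θ(ρ(x)). By (11) and the Lipschitz bound on φ_s, the distributions of (s,c) under ν_x and ν_y differ by O(D(x,y)/ρ(x)) in total variation. Move the common mass inside its cubes, at cost at most the sum of D_s(x,y) over the at most two scales with φ_s(x) > 0. Route the rest through x* and y*, at cost ℓ(x) + ℓ(y) + O(ρ(x)) per unit. This proves (12).

**Comparison with OPT.** By (12), E‖νb‖_Y = O(OPT).

By duality there is a zero-sum vector b′ supported on N with ‖b−b′‖_D = T_N. Since νb′ = b′, property (10) gives

OPT ≤ T_N + ‖b′‖_D ≤ T_N + 8‖νb‖_Y + 8‖ν(b−b′)‖_Y.

By (12) and Markov's inequality, the last term is O(T_N) with probability 0.99. It therefore suffices to compute ‖νb‖_Y with expected absolute error o(OPT).

**Sampling.** We have νb = Σ_{(x,y)∈M₀}(ν_x−ν_y). All the bounds β_{xy} for M₀ can be computed in time Õ(nd), and their sum has mean O(λU). Draw t = ⌈n^{0.1}⌉ pairs as in Lemma 2, obtaining a vector b̃. Output T̂ = ‖b̃‖_Y.

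Call a pair *regular* if each of its endpoints x satisfies H(τ_s x, τ_s x*) ≤ 2000μ whenever φ_s(x) > 0. Each such Hamming distance has mean at most 200μ. So a pair is irregular with probability at most 2^{−μ}, even after conditioning on any one coordinate of one sketch.

The bound β_{xy} is a constant plus a sum of nonnegative terms, each depending on one sketch coordinate. Hence

E Σ_{irregular pairs} β_{xy} = O(2^{−μ}λU).

The vectors of all regular pairs are supported on a common set of at most

m + O(λ)·m²·(k+1)^{2000μ} = 2^{O(μL)}

vertices. This is at most n^{0.01} when c₀ is small. Apply Lemma 2 with the irregular vectors replaced by zero. Restoring them adds expected error at most twice the sum of their bounds. Thus

E‖b̃ − νb‖_Y = O(λU)·(n^{−0.04} + 2^{−μ}) = o(OPT).

Finally, to compute ‖b̃‖_Y we need only N, the O(λm²) attachment vertices and the O(mt) vertices in the support of b̃. Join those in the same cube directly, at their scaled Hamming distance. This preserves their distances in Y and leaves at most n^{0.2} vertices. Exact transshipment on them takes time o(n). ∎

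### 5.3 Proof of Theorem 1

Compute T̂ by Proposition 8. For each of the O(log n) scales, compute an estimate T̂_s by Proposition 7. Put S = T̂ + Σ_s T̂_s. The total time is Õ(nd).

The additive errors over all scales sum to O(λεU) = O(OPT/λ). By (9), E S = O(L)·OPT. So S = O(L)·OPT with probability at least 0.9.

By Markov's inequality, Σ_s T_s ≤ Σ_s T̂_s + o(OPT) with probability 1−o(1). Together with (9) and Proposition 8, this gives OPT ≤ O(S) + o(OPT) with probability at least 0.9, and hence OPT = O(S).

A fixed constant multiple of S therefore lies between OPT and O(log log n)·OPT with probability at least 0.8. Lemma 3 completes the proof. ∎
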